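\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cc}{\mathfrak{c}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Representation formula for symmetric symplectic capacities\\ beyond convexity, and embeddings into cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jin and Lu proved that the symmetrical Hofer--Zehnder and Ekeland--Hofer capacities of a convex domain equal the least action of a brake characteristic. We prove this formula for star-shaped domains whose squared gauge is convex only in the directions of the real part. For convex domains in all dimensions we also show that the symmetrical cylindrical capacity is at most $12$ times the least action, and at most twice the least action after taking a product with a disc. The same bounds hold without an involution. In particular, the cylindrical and Ekeland--Hofer--Zehnder capacities of all convex bodies agree up to an absolute constant, which Gluskin and Ostrover proved for centrally symmetric bodies.
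\end{abstract}

\section{Introduction and main results}\label{sec:intro}

The Hofer--Zehnder and Ekeland--Hofer capacities of a bounded convex domain have a common value $c_{\rm EHZ}$, the least action of a generalized closed characteristic on the boundary \cite{EH89,HZ90,Sik90,AAO14}. Versions of these two capacities that take account of an anti-symplectic involution were introduced by Liu and Wang \cite{LW12} and by Jin and Lu \cite{JL20}, respectively. The main result of \cite{JL20} represents both of them, on convex domains, by the least action of a brake characteristic. We improve that result in two directions. First, we remove the convexity assumption in half of the variables. Second, for convex domains we show that the same least action controls the largest normalized symmetrical capacity, uniformly in the dimension.

\vspace{4pt}\noindent{\bf Notation.} Points of $\R^{2n}$ are written $z=(q,p)$. We put $J_0(q,p)=(-p,q)$, $\omega_0=\langle J_0\cdot,\cdot\rangle$, $X_G=J_0\nabla G$, $\tau_0(q,p)=(q,-p)$ and $L_0=\R^n\times\{0\}$. The action of a loop $x=(q,p)$ is
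$$
A(x)=\frac12\int\langle -J_0\dot x,x\rangle\,dt=\int\langle q,\dot p\rangle\,dt .
$$
The letter $\tau$ denotes a linear anti-symplectic involution of $\R^{2n}$, and $L={\rm Fix}(\tau)$ is its real part. We write $j_\Delta$ and $h_\Delta$ for the gauge and the support function of a set $\Delta$, and $B^m(r)$ for the open ball of radius $r$ about $0\in\R^m$. Statements of \cite{JL20} are numbered as in its version of April 16, 2020.

\subsection{Symmetrical capacities of partially convex domains}

Let $D$ be a $\tau$-invariant domain that meets $L$. Consider the smooth $\tau$-invariant functions $F\ge0$ on $D$ that vanish near some point of $L$ and equal $\max F$ outside a compact subset of $D$. A periodic orbit $x$ of $X_F$ is a {\bf brake orbit} if $x(-t)=\tau x(t)$. The function $F$ is {\bf admissible} if all its brake orbits of period at most $1$ are constant. The {\bf symmetrical Hofer--Zehnder capacity} $c_{{\rm HZ},\tau}(D)$ is the supremum of $\max F$ over admissible $F$. The {\bf symmetrical Ekeland--Hofer capacity} $c_{{\rm EH},\tau}$ is recalled in Section~\ref{sec:prelim}.

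\begin{definition}\label{def:pc}
A domain $D\subset\R^{2n}$ is {\bf $\tau$-star-shaped} if, after a translation by a vector of $L$, it has the form $\{H<1\}$, where $H$ is locally Lipschitz, $\tau$-invariant, positively homogeneous of degree two, and positive away from $0$. It is {\bf partially convex} if in addition $H$ is convex on every affine subspace $z+L$.
\end{definition}

For $\tau=\tau_0$ the last condition says that $H(q,p)$ is convex in $q$. Every bounded $\tau$-invariant convex domain is partially convex. So is $\{|q|^2+V(p)<1\}$, for any even, locally Lipschitz, $2$-homogeneous function $V$ that is positive away from $0$.

Let $\partial H$ be Clarke's generalized gradient \cite{Cl83}, the convex hull of the limits of $\nabla H$ at nearby points of differentiability. A {\bf generalized $\tau$-brake closed characteristic} ({\bf generalized $\tau$-BCC}) on $\partial D$ is a Lipschitz map $x:\R/T\mathbb{Z}\to\partial D$, with $T>0$, such that
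\begin{equation}\label{e:bcc}
-J_0\dot x(t)\in\partial H(x(t))\ \hbox{ a.e.},\qquad x(-t)=\tau x(t).
\end{equation}
Euler's identity gives $A(x)=T$. We denote the set of these actions by $\Sigma_\tau(D)$. For convex $D$ this is the notion used in \cite{JL20}, up to reparametrization \cite[Lemma~4.2]{JL20}. If $H$ is $C^{1,1}$, the solutions of (\ref{e:bcc}) are the ordinary brake characteristics and their iterates.

For $\tau=\tau_0$, $T>0$ and an odd function $p\in W^{1,2}(\R/\mathbb{Z},\R^n)$, put
$$
I_T(p)=\int_0^1\sup_{q\in\R^n}\big\{\langle q,\dot p(t)\rangle-TH(q,p(t))\big\}\,dt,
$$
and define
$$
\mu(D)=\inf\{T>0\mid I_T(p)<0\hbox{ for some such }p\}.
$$

\begin{theorem}\label{th:rep}
Let $D\subset\R^{2n}$ be a partially convex $\tau$-star-shaped domain. Then $\partial D$ carries a generalized $\tau$-BCC $x^*$ such that
\begin{equation}\label{e:rep}
c_{{\rm HZ},\tau}(D)=c_{{\rm EH},\tau}(D)=c_{{\rm EH},\tau}(\partial D)=A(x^*)=\min\Sigma_\tau(D).
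\end{equation}
If $\tau=\tau_0$, this number equals $\mu(D)$.
\end{theorem}

We denote the number in (\ref{e:rep}) by $c_{{\rm EHZ},\tau}(D)$. For convex $D$, formula (\ref{e:rep}) is \cite[Theorems~1.3 and 1.11]{JL20}. The proof given there rests on Clarke's dual action principle \cite{Cl79}, which needs convexity in all variables. We keep the minimax framework of \cite{HZ90,Sik90,JL20}, but use the classical Legendre transform in $q$ alone, together with a different linking set. Convexity in half of the variables was used by Irie \cite{Ir22} to compute symplectic homology. Positivity of one block of the Hessian appears in Zhang's work \cite{Zh15} on minimal periods of brake orbits.

\begin{corollary}\label{cor:prod}
Let $\Delta\subset\R^n_q$ be a bounded convex domain. Let $\Lambda=\{j_\Lambda<1\}\subset\R^n_p$ be a bounded star-shaped domain whose gauge is even and Lipschitz. Then
$$
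c_{{\rm EHZ},\tau_0}(\Delta\times\Lambda)=2\min_{p\in\partial\Lambda}\big(h_\Delta(p)+h_\Delta(-p)\big).
$$
\end{corollary}

For $\Lambda=B^n(1)$ this says that the inequality of \cite[Theorem~1.37]{JL20} is an equality.

The corollary also shows that Theorem~\ref{th:rep} cannot be reduced to the convex case by a change of coordinates. Take $\Lambda\subset\R^2$ containing the unit disc about $(2,0)$ and having $\min_{\partial\Lambda}|p|=r<\pi/4$. Then $B^2(1)\times\Lambda$ contains a unit ball, so it has $c_{\rm HZ}\ge\pi>4r=c_{{\rm HZ},\tau_0}$. Every invariant convex domain has $c_{\rm HZ}\le c_{{\rm HZ},\tau}$, by the two representation formulas. Hence $B^2(1)\times\Lambda$ is not equivariantly symplectomorphic to any of them.

The two nearest variants of the hypothesis of Theorem~\ref{th:rep} are not sufficient.

\begin{proposition}\label{prop:sharp}
For each of the following properties there is a $\tau_0$-star-shaped domain $D\subset\R^4$ that has the property and carries a generalized $\tau_0$-BCC of action less than both $c_{{\rm HZ},\tau_0}(D)$ and $c_{{\rm EH},\tau_0}(D)$:
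\begin{enumerate}
\item[\bf (i)] $H(q,p)$ is convex in $p$;
\item[\bf (ii)] every slice $D\cap(z+L_0)$ is convex.
\end{enumerate}
\end{proposition}

\subsection{Cylindrical capacities of convex bodies}

Let $Z(a)=\{\pi(q_1^2+p_1^2)<a\}$. The {\bf cylindrical capacity} $c_Z(X)$ of a bounded set $X\subset\R^{2n}$ is the infimum of the numbers $a$ such that $\Psi(X)\subset Z(a)$ for some symplectomorphism $\Psi$ of $\R^{2n}$. For $\tau$-invariant $X$ we define the {\bf symmetrical cylindrical capacity} $c_{Z,\tau}(X)$ by requiring also that $\Psi\circ\tau=\tau_0\circ\Psi$. It dominates every invariant that is monotone under equivariant symplectic embeddings and takes the value $a$ on $(Z(a),\tau_0)$. By \cite{LW12}, $c_{{\rm HZ},\tau}$ is such an invariant. For a convex body, $c_{\rm EHZ}$ and $c_{{\rm EHZ},\tau}$ mean the capacities of its interior.

\begin{theorem}\label{th:cylsym}
For every $n$, every $\tau$-invariant convex body $K\subset\R^{2n}$ and every $R>0$,
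$$
c_{{\rm EHZ},\tau}(K)\le c_{Z,\tau}(K)\le12\,c_{{\rm EHZ},\tau}(K),\qquad
c_{Z,\tau\times\tau_0}(K\times B^2(R))\le2\,c_{{\rm EHZ},\tau}(K).
$$
\end{theorem}

The construction works equally well without an involution.

\begin{theorem}\label{th:cyl}
For every $n$, every convex body $K\subset\R^{2n}$ and every $R>0$,
$$
c_{\rm EHZ}(K)\le c_Z(K)\le12\,c_{\rm EHZ}(K),\qquad c_Z(K\times B^2(R))\le2\,c_{\rm EHZ}(K).
$$
\end{theorem}

The displacement energy lies between $c_{\rm HZ}$ and $c_Z$ \cite{HZ94}, so on convex bodies it too agrees with $c_{\rm EHZ}$ up to the factor $12$.

Gluskin and Ostrover \cite{GO16} proved $c_Z(K)\le4c_{\rm EHZ}(K)$ under the assumption $K=-K$. They use linear symplectic maps, and in \cite[Remark~2.7]{GO16} they say that they do not expect their upper and lower bounds to be equivalent for general $K$. In dimension four, Abbondandolo, Edtmair and Kang \cite{AEK} proved $c_Z=c_{\rm EHZ}$ for all convex bodies. We know of no earlier dimension-free bound for arbitrary convex bodies, with or without an involution.

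We do not claim that the constants $12$ and $2$ are optimal, and we do not know whether they can be replaced by $1$. Our theorems give no lower bound for the Gromov width, which can be smaller than $c_{\rm EHZ}$ \cite{HKO}.

\begin{remark}\label{rem:two}
The capacities in Theorems~\ref{th:cylsym} and \ref{th:cyl} are different. Let $K$ be the closed unit polydisc in $\mathbb{C}^2$, with $\tau(z_1,z_2)=(\bar z_2,\bar z_1)$. Along a generalized characteristic each $z_i$ is constant or turns counterclockwise on the unit circle. The brake condition $z_2(t)=\overline{z_1(-t)}$ forces both to make the same number of turns. Thus $c_{{\rm EHZ},\tau}(K)=2\pi$, whereas $c_{\rm EHZ}(K)=\pi$. So the equality of these capacities asserted in the preprint \cite{SL20} fails. By smooth approximation, the bound $2$ for their ratio, due to Kim, Kim and Kwon \cite{KKK}, is optimal.
\end{remark}

\noindent{\bf Organization of the paper.}\\
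$\bullet$ Section~\ref{sec:prelim} sets up the minimax scheme and proves an intersection lemma.\\
$\bullet$ Section~\ref{sec:rep} is devoted to Theorem~\ref{th:rep}.\\
$\bullet$ Section~\ref{sec:ex} contains the proofs of Corollary~\ref{cor:prod} and Proposition~\ref{prop:sharp}.\\
$\bullet$ Section~\ref{sec:cyl} constructs the embeddings of Theorems~\ref{th:cylsym} and \ref{th:cyl}.

\section{Preliminaries}\label{sec:prelim}

We use the setting of \cite[\S1.2]{JL20}. Let $\E$ be the Hilbert space of loops
$$
x=\sum_{j\in\mathbb{Z}}e^{2\pi jtJ_0}x_j,\qquad x_j\in L_0,\qquad \|x\|^2=|x_0|^2+2\pi\sum_j|j||x_j|^2<\infty .
$$
It splits as $\E^-\oplus\E^0\oplus\E^+$ according to the sign of $j$. Put $\F=\E^-\oplus\E^0$, and let $S^+$ be the unit sphere of $\E^+$. The action extends to $\E$ as $A(x)=\frac12(\|x^+\|^2-\|x^-\|^2)$.

The set $\Gamma$ consists of the end maps $\gamma_1$ of the homotopies $(\gamma_u)_{0\le u\le1}$ of $\E$ such that $\gamma_0={\rm id}$, $\gamma_u(\E\setminus\F)=\E\setminus\F$, and
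$$
\gamma_u(x)=a(x,u)x^++b(x,u)x^0+c(x,u)x^-+k(x,u).
$$
Here $(a,b,c,k):\E\times[0,1]\to(0,\infty)^3\times\E$ is continuous and sends bounded sets to precompact sets. For a continuous $\tau_0$-invariant function $G\ge0$ of at most quadratic growth, set
$$
\Phi_G(x)=A(x)-\mathfrak{b}_G(x),\qquad \mathfrak{b}_G(x)=\int_0^1G(x)\,dt,\qquad \cc(G)=\sup_{\gamma\in\Gamma}\,\inf_{\gamma(S^+)}\Phi_G .
$$
Clearly $\cc(G)$ is non-increasing in $G$.

Let $X$ be bounded and $\tau_0$-invariant, with $X\cap L_0\ne\emptyset$. Then $c_{{\rm EH},\tau_0}(X)$ is the infimum of $\cc(G)$ over the class $\mathcal{F}(X)$ of those $G$ that vanish near $\overline X$ and, outside a compact set, equal $a|z|^2+\langle z,z_0\rangle+b$ with $a>\pi$, $z_0\in L_0$, $b\in\R$. Any $\tau$ is conjugate to $\tau_0$ by a linear symplectic map, and $c_{{\rm EH},\tau}$ is defined by means of such a map.

We shall use the following known facts.
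\begin{enumerate}
\item[\bf (F1)] Both symmetrical capacities are monotone under inclusion, invariant under translations by $L_0$, and homogeneous of degree two under dilations \cite[Propositions~1.2, 1.7]{JL20}.
\item[\bf (F2)] $\Gamma$ is closed under composition \cite[Proposition~3.1]{JL20}.
\item[\bf (F3)] If $\nabla G$ is globally Lipschitz, then $\nabla\Phi_G(x)=x^+-x^--\nabla\mathfrak{b}_G(x)$, where $\nabla\mathfrak{b}_G$ is Lipschitz and compact. The critical points of $\Phi_G$ are the $1$-periodic brake orbits of $X_G$. See \cite[Chapter~3]{HZ94} and \cite[\S2]{JL20}.
\item[\bf (F4)] If $D=\{H<1\}$ is $\tau_0$-star-shaped and $H$ is smooth away from $0$, then $\Sigma_{\tau_0}(D)$ has empty interior. See \cite{Sik90} and \cite[Lemma~6.1]{JL20}.
\end{enumerate}

The first lemma is the usual minimax argument of \cite{Sik90,JL20}. We include it to show that it needs no convexity.

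\begin{lemma}\label{lem:minimax}
Let $D$ and $H$ be as in {\rm(F4)}, and let $0<T\notin\Sigma_{\tau_0}(D)$. Let $G\ge0$ be smooth and $\tau_0$-invariant, zero near a point $z_0\in L_0$, and equal to $TH+{\rm const}$ outside a compact set. Then $\cc(G)>0$. If $\cc(G)$ is finite, it is a critical value of $\Phi_G$.
\end{lemma}

\begin{proof}
We have $G(z)\le C|z-z_0|^3$, and $\E$ embeds continuously in $L^3$. Hence $\Phi_G\ge\varepsilon^2/2-C'\varepsilon^3$ on $z_0+\varepsilon S^+$. The map $x\mapsto z_0+\varepsilon x$ lies in $\Gamma$, so $\cc(G)>0$.

Let $\nabla\Phi_G(x_k)\to0$, and suppose that $\|x_k\|\to\infty$. Since $\nabla G-T\nabla H$ is bounded, $y_k=x_k/\|x_k\|$ satisfies $y_k^+-y_k^--T\nabla\mathfrak{b}_H(y_k)\to0$. By (F3) and $\dim\E^0<\infty$, a subsequence converges to a nonzero $1$-periodic brake orbit of $X_{TH}$. Rescaling this orbit gives $T\in\Sigma_{\tau_0}(D)$, a contradiction. So $(x_k)$ is bounded, and by (F3) it has a convergent subsequence. Thus $\Phi_G$ satisfies the Palais--Smale condition.

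Suppose that $\cc(G)$ is finite. Choose a smooth $\rho:\R\to[0,1]$ with $\rho=0$ on $(-\infty,0]$ and $\rho=1$ on $[\cc(G)/2,\infty)$. By variation of constants, the flow of the vector field $x^+-x^--\rho(\Phi_G(x))\nabla\mathfrak{b}_G(x)$ has the form $e^ux^++x^0+e^{-u}x^-$ plus a compact map. It preserves $\F$, because $\Phi_G\le0$ there. So its time-$u$ maps lie in $\Gamma$. On $\{\Phi_G\ge\cc(G)/2\}$ it is the gradient flow of $\Phi_G$. If $\cc(G)$ were a regular value, then for small $\varepsilon>0$ one of these maps would send $\{\Phi_G\ge\cc(G)-\varepsilon\}$ into $\{\Phi_G\ge\cc(G)+\varepsilon\}$. By (F2) this contradicts the definition of $\cc(G)$.
\end{proof}

In the next lemma it is essential that $Q$ need not be compact.

\begin{lemma}\label{lem:link}
Let $Q:\F\to\E^+$ be a bounded linear map, let $e\in\E^+\setminus\{0\}$, and let $\gamma\in\Gamma$. Then $\gamma(S^+)$ meets the set
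$$
\{v+\sigma Qv\mid v\in\F,\ 0\le\sigma\le1\}\ \cup\ \{v+Qv+se\mid v\in\F,\ s\ge0\}.
$$
\end{lemma}

\begin{proof}
Let $(\gamma_u)$ be a homotopy for $\gamma$, and let $P$ be the orthogonal projection onto $\F$. For $x\in\E^+$ we have $P\gamma_u(x)=Pk(x,u)$. Therefore
$$
f_{u,\sigma,s}(x)=a(x,u)^{-1}\big(\gamma_u(x)^+-\sigma QP\gamma_u(x)-se\big)
$$
is a family of compact perturbations of the identity on the closed unit ball of $\E^+$. Move the parameter $(u,\sigma,s)$ along the segments
$$
(0,0,0)\to(1,0,0)\to(1,1,0)\to(1,1,s_0).
$$
At the start the Leray--Schauder degree over $0$ is $1$. For large $s_0$ the last map has no zero. So some map of the family has a zero $x\in S^+$. This cannot happen on the first segment, since $\gamma_u(x)\notin\F$. On the other two segments it gives the assertion, with $v=P\gamma(x)$.
\end{proof}

\section{Proof of Theorem~\ref{th:rep}}\label{sec:rep}

By a linear symplectic change of coordinates and a translation we may assume that $\tau=\tau_0$ and $D=\{H<1\}$. We write $\Sigma(D)=\Sigma_{\tau_0}(D)$ and fix $c_0>0$ with $H(z)\ge c_0|z|^2$. Then
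$$
I_T(p)\le\int_0^1\Big(\frac{|\dot p|^2}{4c_0T}-c_0T|p|^2\Big)dt ,
$$
so $\mu(D)<\infty$. Since $I_T$ depends only on the function $TH$, and is non-increasing in it, $\mu$ is monotone under inclusion and homogeneous of degree two under dilations.

\subsection{Bounds for arbitrary star-shaped domains}

\begin{proposition}\label{prop:star}
For every $\tau_0$-star-shaped domain $D$ there is $T_*\in\Sigma(D)$ such that
$$
T_*\le c_{{\rm HZ},\tau_0}(D)\le\mu(D),\qquad T_*\le c_{{\rm EH},\tau_0}(\partial D)\le c_{{\rm EH},\tau_0}(D)\le\mu(D).
$$
\end{proposition}

\begin{proof}
{\bf Step 1.} {\it If $T>\mu(D)$, $b\ge0$ and $G\ge\max\{0,TH-b\}$, then $\cc(G)\le b$.}

Choose an odd function $p=\sum_{j\ge1}p_j\sin2\pi jt$ with $I_T(p)<0$. Then $p\ne0$. Define
$$
e=\sum_{j\ge1}e^{2\pi jtJ_0}(p_j,0),\qquad Q\Big(\sum_{j\le0}e^{2\pi jtJ_0}v_j\Big)=\sum_{j\ge1}e^{2\pi jtJ_0}v_{-j}.
$$
We have $\|Qv\|=\|v^-\|$. Hence $\Phi_G\le A\le0$ on the first set in Lemma~\ref{lem:link}.

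The loop $v+Qv$ takes values in $L_0$, and the second component of $e$ is $p$. So every point of the second set has the form $x=(q,sp)$ with $s\ge0$. If $s=0$ then $\Phi_G(x)\le0$. If $s>0$, the homogeneity of $H$ gives
$$
\Phi_G(x)\le b+s^2\int_0^1\big(\langle q/s,\dot p\rangle-TH(q/s,p)\big)\,dt\le b+s^2I_T(p)\le b .
$$
The claim now follows from Lemma~\ref{lem:link}.

\vspace{4pt}\noindent{\bf Step 2.} {\it $c_{{\rm EH},\tau_0}(\partial D)\le c_{{\rm EH},\tau_0}(D)\le\mu(D)$.}

The first inequality holds because $\mathcal{F}(D)\subset\mathcal{F}(\partial D)$. Let $T>\mu(D)$ and $\varepsilon>0$. If $a$ is large, and then $C$ is large, the function $G=\max\{0,\,T(H-1-\varepsilon),\,a|z|^2-C\}$ belongs to $\mathcal{F}(D)$. Step~1 gives $\cc(G)\le T(1+\varepsilon)$, which proves the second inequality.

\vspace{4pt}
In Steps 3 and 4 we assume that $H$ is smooth away from $0$. We use the following consequence of homogeneity. If $x$ is a brake orbit of $X_{f\circ H}$ of period $T$ on the level $H=s>0$, then
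\begin{equation}\label{e:radial}
A(x)=Tsf'(s),\qquad\hbox{and}\qquad Tf'(s)\in\Sigma(D)\ \hbox{ if }f'(s)>0 .
\end{equation}
Also, if $|\nabla H|\le C$ on $\partial D$, a solution of (\ref{e:bcc}) has length at most $CT$. Hence $T=A(x)\le\frac12C^2T^2$, that is,
\begin{equation}\label{e:low}
T\ge2/C^2\qquad\hbox{for all }T\in\Sigma(D).
\end{equation}

\noindent{\bf Step 3.} {\it For smooth $H$, the set $\Sigma(D)$ is nonempty and $\inf\Sigma(D)\le c_{{\rm EH},\tau_0}(\partial D)$.}

Let $G\in\mathcal{F}(\partial D)$. By (F4) we can choose a smooth $f\ge0$ with $f\circ H\ge G$ that is constant near $0$, non-increasing on $[0,1]$, zero near $1$, convex on $[1,\infty)$, and affine near infinity with a slope $T>\mu(D)$ not in $\Sigma(D)$. By Step~1 and Lemma~\ref{lem:minimax}, $\cc(f\circ H)$ is a positive critical value. By (\ref{e:radial}) it equals $sf'(s)-f(s)$ for some $s$. Positivity forces $f'(s)>0$, so $s>1$ and $f'(s)\in\Sigma(D)$. Convexity gives $f(s)\le(s-1)f'(s)$. Hence
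$$
\cc(G)\ge\cc(f\circ H)\ge f'(s)\ge\inf\Sigma(D).
$$

\noindent{\bf Step 4.} {\it For smooth $H$, we have $\inf\Sigma(D)\le c_{{\rm HZ},\tau_0}(D)\le\mu(D)$.}

Let $f:[0,1]\to\R$ be smooth, zero near $0$ and constant near $1$, with $0\le f'<\inf\Sigma(D)$. By (\ref{e:radial}), $f\circ H$ is admissible. Its maximum can be taken arbitrarily close to $\inf\Sigma(D)$. This proves the first inequality.

Next let $F$ be a function as in the definition of $c_{{\rm HZ},\tau_0}(D)$, with $m=\max F>\mu(D)$. Pick $T\in(\mu(D),m)\setminus\Sigma(D)$. Round off the corner of $s\mapsto\max\{m,Ts\}$ near $s=m/T>1$ to get a smooth convex function $f$. Then $f'\le T$ and $f(s)\ge Ts$. Let $G=F$ on $D$ and $G=f\circ H$ elsewhere. By Step~1 and Lemma~\ref{lem:minimax}, $X_G$ has a $1$-periodic brake orbit $x$ with $\Phi_G(x)>0$. It is nonconstant, because $G\ge0$. An orbit not contained in $D$ lies on a level $H=s\ge1$ and has $\Phi_G=sf'(s)-f(s)\le0$. So $x$ lies in $D$, and $F$ is not admissible.

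\vspace{4pt}\noindent{\bf Step 5.} {\it The general case.}

Let $(\rho_k)$ be a smooth nonnegative approximate identity on $O(2n)$, with supports shrinking to the unit element, that is invariant under conjugation by $\tau_0$. Put
$$
H_k(z)=\int_{O(2n)}H(gz)\rho_k(g)\,dg,\qquad D_k=\{H_k<1\}.
$$
Each $D_k$ is $\tau_0$-star-shaped, $H_k$ is smooth away from $0$, and $H_k/H\to1$ uniformly. By monotonicity and homogeneity, $c_{{\rm HZ},\tau_0}(D_k)\to c_{{\rm HZ},\tau_0}(D)$ and $\mu(D_k)\to\mu(D)$.

The gradients $\nabla H_k(z)=\int g^{T}\nabla H(gz)\rho_k(g)\,dg$ are locally bounded, uniformly in $k$. Since $\partial H$ is upper semicontinuous and has convex values,
\begin{equation}\label{e:usc}
{\rm dist}\big(\nabla H_k(z_k),\partial H(z)\big)\to0\qquad\hbox{whenever }z_k\to z\ne0 .
\end{equation}
Choose $T_k\in\Sigma(D_k)$ with $T_k\le\inf\Sigma(D_k)+1/k$, and $1$-periodic brake orbits $x_k$ of $T_kX_{H_k}$ on $\partial D_k$. By (\ref{e:low}) and Step~4, we may pass to a subsequence along which $T_k\to T_*\in(0,\infty)$. The loops $x_k$ are uniformly Lipschitz. So we may also assume that $x_k\to x$ uniformly and $\dot x_k\to\dot x$ weakly in $L^2$. The limit lies on $\partial D$ and satisfies the brake condition. By (\ref{e:usc}) and Mazur's lemma, $-J_0\dot x\in T_*\partial H(x)$ almost everywhere. Hence $T_*\in\Sigma(D)$.

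Letting $k\to\infty$ in Step~4 gives $T_*\le c_{{\rm HZ},\tau_0}(D)\le\mu(D)$. Every $G\in\mathcal{F}(\partial D)$ lies in $\mathcal{F}(\partial D_k)$ for large $k$, so Step~3 gives $\cc(G)\ge T_*$. Together with Step~2 this completes the proof.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{th:rep}}

Now let $H$ be convex in $q$. By Proposition~\ref{prop:star} it suffices to show that $\mu(D)\le T$ for every $T\in\Sigma(D)$. We have
\begin{equation}\label{e:sub}
H(q',p)\ge H(q,p)+\langle\xi,q'-q\rangle\qquad\hbox{for all }(\xi,\xi')\in\partial H(q,p),\ q'\in\R^n .
\end{equation}
Indeed, this holds for the gradient at a point of differentiability, and it passes to limits and convex combinations.

Let $x=(q,p)$ be a generalized $\tau_0$-BCC of action $T$, rescaled to have period $1$. Then $p$ is odd and $(\dot p,-\dot q)\in T\partial H(q,p)$. By (\ref{e:sub}), the supremum in the definition of $I_T(p)$ is attained at $q(t)$ for almost every $t$. Therefore
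$$
I_T(p)=A(x)-T\int_0^1H(x)\,dt=0 .
$$
Since $A(x)>0$, the function $p$ is not zero. For $T'>T$ we obtain
$$
I_{T'}(p)\le I_T(p)-(T'-T)c_0\int_0^1|p|^2\,dt<0 .
$$
Thus $\mu(D)\le T$. \qed

\section{Proofs of Corollary~\ref{cor:prod} and Proposition~\ref{prop:sharp}}\label{sec:ex}

\begin{proof}[Proof of Corollary~\ref{cor:prod}]
We may assume that $0\in\Delta$. Then $H=\max\{j_\Delta(q)^2,j_\Lambda(p)^2\}$ is convex in $q$, so Theorem~\ref{th:rep} applies. Put $w(p)=h_\Delta(p)+h_\Delta(-p)$.

Let $p_0\in\partial\Lambda$ and $U=(-h_\Delta(-p_0),h_\Delta(p_0))$. Then $j_U(r)=\min\{j_\Delta(q)\mid\langle q,p_0\rangle=r\}$. So on curves of the form $\eta(t)p_0$, the functional $I_T$ coincides with the corresponding functional of the planar rectangle $U\times(-1,1)$, evaluated at $\eta$. By Theorem~\ref{th:rep} for this rectangle,
$$
\mu(\Delta\times\Lambda)\le\mu(U\times(-1,1))=2w(p_0).
$$

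Conversely, let $x=(q,p)$ be a generalized $\tau_0$-BCC. If $p$ stayed in $\Lambda$, then $H$ would be independent of $p$ near $x$. Then $q$ would be constant and $A(x)=0$, which is impossible. So $p$ passes successively through $0,p_0,0,-p_0,0$ for some $p_0\in\partial\Lambda$. For $q'\in\Delta$ we have $H(q',p)\le1=H(q,p)$, so (\ref{e:sub}) gives $\langle q,\dot p\rangle\ge h_\Delta(\dot p)$. Hence $A(x)\ge\int h_\Delta(\dot p)\,dt\ge2w(p_0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Fix $0<\delta<1/10$. Suppose that a segment of length $d$ meets the boundary of a convex domain $\Delta\subset\R^2$ orthogonally at both ends. The boundary of the product of this segment with the parallel diameter of $B^2(r)$ is a generalized $\tau_0$-BCC on $\partial(\Delta\times B^2(r))$, of action $2dr$. Note also that the gauge of a union of two star-shaped domains is the minimum of their gauges.

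{\bf (i)} Let $E$ be the ellipse $\{(q_1-2)^2/9+q_2^2/\delta^2<1\}$, and let $D=(B^2(1)\cup E)\times B^2(1)$. Its squared gauge is convex in $p$. The minor axis of $E$ is disjoint from the closed unit disc, so $4\delta\in\Sigma(D)$. Both capacities of $D$ are at least $4$, by (F1) and Corollary~\ref{cor:prod}.

{\bf (ii)} Let $\Delta$ be the open disc of radius $5\delta$ about $(3\delta,0)$. Put
$$
D_1=\Delta\times B^2(\delta),\qquad D_2=\{|q|<\delta+|p|,\ |p|<1\},\qquad D=D_1\cup D_2 .
$$
The gauge of $D_2$ is $\max\{(|q|-|p|)/\delta,\,|p|\}$. Since $B^2(2\delta)\subset\Delta$, every nonempty slice of $D$ is a disc. The diameter $\{q_1=3\delta\}$ of $\Delta$ gives a generalized $\tau_0$-BCC on $\partial D_1$ that misses $\overline{D_2}$. Hence $20\delta^2\in\Sigma(D)$.

Now let $(q,p)$ be a generalized $\tau_0$-BCC on $\partial D_2$, of period $T$. Where $|p|<1$, equation (\ref{e:bcc}) gives $\frac{d}{dt}\langle q,p\rangle=\frac2\delta(|q|+|p|)>0$. By periodicity, $|p|$ must reach $1$, so the odd loop $p$ has length at least $4$. As $|\dot p|\le2/\delta$, we get $T\ge2\delta$. By Proposition~\ref{prop:star} and (F1), both capacities of $D$ are at least $2\delta>20\delta^2$.
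\end{proof}

\section{Proofs of Theorems~\ref{th:cylsym} and \ref{th:cyl}}\label{sec:cyl}

The lower bounds follow from the monotonicity and normalization of $c_{\rm HZ}$ and $c_{{\rm HZ},\tau}$. We prove the upper bounds of both theorems together.

In the {\bf symmetric case} (Theorem~\ref{th:cylsym}) we may assume that $\tau=\tau_0$. A function $f$ is then {\bf even} if $f\circ\tau_0=f$ and {\bf odd} if $f\circ\tau_0=-f$, and a map is {\bf equivariant} if it commutes with $\tau_0$. In the {\bf general case} (Theorem~\ref{th:cyl}) these three words impose no condition. We write $\bar c$ for $c_{Z,\tau_0}$ in the first case and for $c_Z$ in the second. For affine functions $f,g$, the Poisson bracket $\{f,g\}=\langle J_0\nabla f,\nabla g\rangle$ is a number.

\subsection{Sweeps and a straightening lemma}

\begin{definition}\label{def:sweep}
A {\bf sweep} of a convex body $K$ is a pair of integrable families $u_t^+,u_t^-$, $0\le t\le1$, of affine functions on $\R^{2n}$ such that
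$$
u_t^\pm\ge0\ \hbox{ on }K,\qquad\int_0^1(u_t^++u_t^-)\,dt\equiv1 .
$$
We require $u_t^-=u_t^+\circ\tau_0$ in the symmetric case, and $u_t^-=0$ in the general case. The {\bf weight} of the sweep is
$$
\alpha=\int_0^1\{\theta_t,u_t^+-u_t^-\}\,dt,\qquad\hbox{where}\quad\theta_t=\int_0^t(u_s^++u_s^-)\,ds .
$$
\end{definition}

Sweeps are a reformulation of the test loops in Clarke's dual principle. For polytopes in the general case, $\alpha$ corresponds to the sum in Haim-Kislev's formula \cite{HK19}.

\begin{lemma}\label{lem:sweep}
Let $c$ be $c_{{\rm EHZ},\tau_0}(K)$ in the symmetric case and $c_{\rm EHZ}(K)$ in the general case. Then $K$ has a sweep of weight $1/(2c)$.
\end{lemma}

\begin{proof}
Let $x=(q,p)$ be a generalized closed characteristic of action $c$ on $\partial K$. In the symmetric case take it to be a brake characteristic. Since $-J_0\dot x(t)$ is an outer normal of $K$ at $x(t)$, the affine function
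$$
u_t(z)=\frac1{2c}\langle-J_0\dot x(t),x(t)-z\rangle
$$
is nonnegative on $K$. Its integral over a period is $1$, and its gradient is $J_0\dot x(t)/(2c)$.

In the general case give $x$ the period $1$ and put $u_t^+=u_t$. Then
$$
4c^2\alpha=\int_0^1\langle x(t)-x(0),-J_0\dot x(t)\rangle\,dt=2c .
$$
In the symmetric case give $x$ the period $2$ and put $u_t^\pm=u_{\pm t}$. The brake condition gives $u_{-t}=u_t\circ\tau_0$, and
$$
4c^2\alpha=\int_0^1\big\langle x(t)-x(-t),-J_0(\dot x(t)-\dot x(-t))\big\rangle\,dt=-4\int_0^1\langle p,\dot q\rangle\,dt=2c .
$$
So $\alpha=1/(2c)$ in both cases.
\end{proof}

The next lemma is an equivariant form of a standard suspension construction; compare \cite{LM95}.

\begin{lemma}\label{lem:straight}
Let $X\subset\R^{2n}$ be compact, and $\tau_0$-invariant in the symmetric case. Suppose that every line parallel to the $p_1$-axis meets $X$ in a set of diameter less than $1$. Then $\bar c(X)\le\max_Xq_1-\min_Xq_1$.
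\end{lemma}

\begin{proof}
Write $z=(q_1,p_1,\hat z)$. On each of these lines, $X$ lies in an open interval of length $1$. By compactness the same interval works for all nearby lines. A partition of unity therefore gives a compactly supported smooth function $h(q_1,\hat z)$ with $|p_1-h|<1/2$ on $X$. In the symmetric case the function $-h(q_1,\tau_0\hat z)$ has the same property, so by averaging we may take $h$ odd.

Let $\psi_s$ be the flow on $\R^{2n-2}$ of the time-dependent Hamiltonian $h(s,\cdot)$. The map
$$
\Theta(q_1,p_1,\hat z)=\big(q_1,\ p_1+h(q_1,\psi_{q_1}\hat z),\ \psi_{q_1}\hat z\big)
$$
is an equivariant symplectomorphism. Moreover $\Theta^{-1}(X)\subset U\times(-\frac12,\frac12)\times\R^{2n-2}$, where $U=[\min_Xq_1,\max_Xq_1]$.

Let $b$ exceed the length of $U$. Let $\ell(r)$ be the length of the chord $\{q_1=r\}$ of the centred disc of area $b$. Choose a diffeomorphism $\phi$ of $\R$ with $\phi'\cdot(\ell\circ\phi)=1$ on $U$. The equivariant area-preserving map $(q_1,p_1)\mapsto(\phi(q_1),p_1/\phi'(q_1))$ sends $U\times(-\frac12,\frac12)$ into that disc.
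\end{proof}

\subsection{The embedding construction}

\begin{proposition}\label{prop:embed}
Let $K$ have a sweep of weight $\alpha>0$. Suppose that some nonconstant even affine function $f$ satisfies $\{f,u_t^\pm\}=0$ for all $t$. Then $\bar c(K)\le1/\alpha$.
\end{proposition}

The idea is to repeat the sweep periodically and to use a large multiple of $f$ as its parameter. This produces a function with oscillation close to $1/\alpha$ on $K$, whose Hamiltonian flow leaves $K$ for good in time less than $1$. Using a symplectic coordinate as a time variable is familiar from stable displacement \cite{Po98} and multiple folding \cite{Sc05}. The rapid oscillation is in the spirit of convex integration \cite{Gr86}.

\begin{proof}
Fix $c>1/(2\alpha)$. We shall prove that $\bar c(K)\le2c$.

\vspace{4pt}\noindent{\bf Step 1.} {\it Normalizing the sweep.}

After an equivariant affine symplectic change of coordinates we have $f=q_n$. Write $z=(z',q_n,p_n)$. The functions $u_t^\pm$ do not depend on $p_n$, so their brackets involve only their $z'$-gradients. In particular $n\ge2$, since $\alpha\neq0$.

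Let $w=\int_0^1(u_t^+-u_t^-)\,dt$. Put $w'=w$ if $\nabla_{z'}w\ne0$, and $w'=p_1$ otherwise. In the latter case $w$ commutes with all functions independent of $p_n$. Extend $u_t^\pm$ with period $1$ for the moment. Replacing $u_t^\pm$ by $u_{t+r}^\pm$ keeps $w$, changes $\theta_t$ to $\theta_{t+r}-\theta_r$, and changes $\alpha$ to $\alpha-\{\theta_r,w\}$. Choose $r$ to minimize the periodic function $r\mapsto\{\theta_r,w'\}$, which vanishes at $r=0$. After this shift the weight has not decreased, and
\begin{equation}\label{e:half}
\{\theta_t,w'\}\ge0\qquad\hbox{for all }t\in[0,1].
\end{equation}
Next reparametrize the sweep by a slightly shorter interval inside $(0,1)$, extend it by zero, and convolve it in $t$ with a nonnegative mollifier. This keeps $w$ and (\ref{e:half}), and changes $\alpha$ arbitrarily little. So we may assume that $u_t^\pm$ is smooth in $t$ with support in $(0,1)$, and that still $2c\alpha>1$.

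Fix $\eta\in(0,1/4)$ with $1+4\eta<2c\alpha$. Choose an even linear function $\xi$ of $z'$ with $\{\xi,w'\}>0$ and $|\xi|\le\eta$ on $K$. Then $\{\xi,w\}\ge0$. So the function
$$
a(t)=\{\theta_t+\xi,\,u_t^+-u_t^-\}
$$
satisfies $\int_0^1a\,dt\ge\alpha$.

\vspace{4pt}\noindent{\bf Step 2.} {\it A periodic family of functions.}

Since $2c\int_0^1|a|\,dt>1+4\eta$, there is a smooth function $\sigma\ge0$, supported in $(0,1)\cup(1,2)$, such that
\begin{equation}\label{e:sigma}
\sigma\le2c|a|\ \hbox{ on }[0,1],\qquad\int_0^1\sigma\,dt=1+4\eta,\qquad\int_1^2\sigma\,dt=2-4\eta .
\end{equation}
Put $u_t^\pm=0$ for $t\in[1,2]$, and extend $u_t^\pm$ and $\sigma$ with period $2$. Define the even affine functions
$$
y_t=\xi+2\eta+\int_0^t\big(u_s^++u_s^--\sigma(s)\big)\,ds,\qquad t\in\R .
$$
They do not depend on $p_n$, and $y_{t+2}=y_t-2$. By (\ref{e:half}) we have $\{y_t,w'\}>0$, so
\begin{equation}\label{e:nonzero}
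\nabla_{z'}y_t\ne0\qquad\hbox{for all }t .
\end{equation}
On $K$ we have $0\le\theta_t\le1$ for $t\in[0,1]$, and therefore
\begin{equation}\label{e:range}
|y_t|\le1+3\eta\le2-\eta\ \hbox{ for }t\in[0,1],\qquad -2+\eta\le y_t\le-\eta\ \hbox{ for }t\in[1,2].
\end{equation}

Let $\varphi$ be a smooth function on $\R$ whose derivative has period $2$, equals $c\sigma+\eta$ on $[0,1]$, and equals $\eta$ on $[1,2]$. Then
$$
\varphi(t+2)=\varphi(t)+M,\qquad M=c(1+4\eta)+2\eta .
$$
Choose a diffeomorphism $\chi$ of $\R$ with $\chi'>0$ such that
\begin{equation}\label{e:chi}
\chi(y+2)=\chi(y)+M,\qquad\chi'\le\frac{\eta}{2(1+\max\sigma)}\ \hbox{ on }[-2+\eta,-\eta].
\end{equation}
The function
$$
F(t,z)=\varphi(t)+\chi(y_t(z))
$$
has period $2$ in $t$. By (\ref{e:range}) and (\ref{e:chi}), its oscillation on $\R\times K$ is at most
\begin{equation}\label{e:osc}
M+\chi(2-\eta)-\chi(-2+\eta)=2M+\chi(-\eta)-\chi(-2+\eta)\le2M+\eta .
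\end{equation}
For $N>0$ define $G(z)=F(Nq_n,z)$.

\vspace{4pt}\noindent{\bf Step 3.} {\it For large $N$, no orbit $z(\cdot)$ of $X_G$ has $z(0)\in K$ and $z(\lambda)\in K$ with $\lambda\ge1$.}

With $t=Nq_n$ and $\kappa=\chi'(y_t(z))>0$ we have
$$
X_G=\kappa J_0\nabla y_t+N\,\partial_tF\,\frac{\partial}{\partial p_n},\qquad
\partial_tF=\varphi'(t)+\kappa\big(u_t^++u_t^--\sigma(t)\big).
$$
Along an orbit, $t$ is constant. Every affine function $u$ independent of $p_n$ has derivative $\kappa\{y_t,u\}$ along it. In particular $y_t$ and $\kappa$ are constant, and $u_t^\pm$ and $\partial_tF$ are affine functions of time.

Suppose that $z(0),z(\lambda)\in K$ with $\lambda\ge1$. The functions $u_t^\pm$ are nonnegative at both of these points. So their mean values $\bar u^\pm$ over the time interval $[0,\lambda]$ satisfy
$$
\bar u^\pm\ge\tfrac12\lambda\kappa\,|\{y_t,u_t^\pm\}| .
$$
Let $m$ be the mean value of $\partial_tF$ over $[0,\lambda]$. By periodicity we may reduce $t$ modulo $2$. If $t\in[0,1]$, then $\bar u^++\bar u^-\ge\kappa|a(t)|/2\ge\kappa\sigma/(4c)$ by (\ref{e:sigma}). Hence
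$$
m\ge\eta+c\sigma-\kappa\sigma+\frac{\kappa^2\sigma}{4c}=\eta+\frac{\sigma\,(2c-\kappa)^2}{4c}\ge\eta .
$$
If $t\in[1,2]$, then $m=\eta-\kappa\sigma\ge\eta/2$ by (\ref{e:range}) and (\ref{e:chi}).

Put $C=\max\chi'\cdot\max_t|\partial y_t/\partial q_n|$, which does not depend on $N$. In both cases
$$
p_n(z(\lambda))-p_n(z(0))\ge\lambda\,(N\eta/2-C).
$$
For large $N$ this exceeds the diameter of $K$, a contradiction. We fix such an $N$.

\vspace{4pt}\noindent{\bf Step 4.} {\it There is an equivariant symplectomorphism $\Psi$ of $\R^{2n}$ with $q_1\circ\Psi=G$.}

Write $y_{Nq_n}(z)=\langle\nu(q_n),z'\rangle+k(q_n)$. The smooth curve $\nu$ avoids $0$ by (\ref{e:nonzero}). The group of equivariant linear symplectic maps of $\R^{2n-2}$ acts transitively on the nonzero even linear functions. By path lifting, this group contains a smooth curve $S(q_n)$, $q_n\in\R$, such that the first coordinate of $S(q_n)z'$ is $\langle\nu(q_n),z'\rangle$. With $\dot S=dS/dq_n$, the diffeomorphism
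$$
\Psi_1(z',q_n,p_n)=\big(Sz',\ q_n,\ p_n+\tfrac12\omega_0(Sz',\dot Sz')\big)
$$
is equivariant and preserves the primitive $\frac12\omega_0(z',dz')-p_n\,dq_n$ of $\omega_0$. Let $\Psi_2$ be the cotangent lift of the diffeomorphism
$$
(q_1,\dots,q_n)\mapsto\big(\varphi(Nq_n)+\chi(q_1+k(q_n)),\ q_2,\dots,q_n\big)
$$
of $\R^n$. It is equivariant, and $\Psi=\Psi_2\circ\Psi_1$ has the required property.

\vspace{4pt}
The map $\Psi$ carries $X_G$ to $X_{q_1}=\partial/\partial p_1$. By Step~3, Lemma~\ref{lem:straight} applies to $\Psi(K)$, and (\ref{e:osc}) gives $\bar c(K)\le2M+\eta$. Letting $\eta\to0$ we obtain $\bar c(K)\le2c$.
\end{proof}

\subsection{Completing the proofs}

Let $c$ and $u_t^\pm$ be given by Lemma~\ref{lem:sweep}, so that $\alpha=1/(2c)$. Regarded as functions on $\R^{2n+2}$, the $u_t^\pm$ form a sweep of $K\times\overline{B^2(R)}$ with the same weight, and they commute with $q_{n+1}$. Proposition~\ref{prop:embed} gives $\bar c(K\times B^2(R))\le2c$. It remains to prove that $\bar c(K)\le6/\alpha=12c$.

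Let $\beta>0$ be the maximum of $\{f,g\}$ over even affine $f$ and odd affine $g$ whose oscillations on $K$ are at most $1$. Fix a maximizing pair $f,g$. We may assume that $|g|\le1/2$ on $K$. This is automatic in the symmetric case, and is achieved by adding a constant in the general case.

\vspace{4pt}\noindent{\bf Case I: $\beta\ge\alpha/6$.} For $\varepsilon>0$, the functions $(1+\varepsilon)f/\beta$ and $g/(1+\varepsilon)$ are the coordinates $q_1$ and $p_1$ of an equivariant affine symplectic map. Lemma~\ref{lem:straight} gives $\bar c(K)\le1/\beta\le6/\alpha$. This is the linear bound of Gluskin and Ostrover \cite[Remark~2.7]{GO16}.

\vspace{4pt}\noindent{\bf Case II: $\beta<\alpha/6$.} We modify the sweep so that it commutes with $f$. Put
$$
r_t^\pm=\{f,u_t^\pm\}/\beta,\qquad r_t=r_t^+-r_t^-,\qquad\tilde u_t^\pm=u_t^\pm-r_t^\pm g+\tfrac12|r_t^\pm| .
$$
Then $\tilde u_t^\pm\ge0$ on $K$ and $\{f,\tilde u_t^\pm\}=0$. In the general case $r_t^-=0$ and $\tilde u_t^-=0$. In the symmetric case $r_t^-=-r_t^+$ and $\tilde u_t^-=\tilde u_t^+\circ\tau_0$. In both cases $|r_t^+|+|r_t^-|=|r_t|$.

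The affine function $g_1=\int_0^1{\rm sgn}(r_t)(u_t^+-u_t^-)\,dt$ is odd, and $|g_1|\le1$ on $K$. By the definition of $\beta$,
\begin{equation}\label{e:r}
\int_0^1|r_t|\,dt=\{f,g_1\}/\beta\le2 .
\end{equation}
Put $P_t=\int_0^t(r_s^++r_s^-)\,ds=\{f,\theta_t\}/\beta$ and $Q_t=\{\theta_t,g\}$. Both vanish at $t=0$ and at $t=1$. It follows that $\int_0^1(\tilde u_t^++\tilde u_t^-)\,dt$ is the constant
$$
m=1+\tfrac12\int_0^1|r_t|\,dt\le2 .
$$
So $\tilde u_t^\pm/m$ is a sweep. Its weight $\tilde\alpha$ satisfies
$$
m^2\tilde\alpha=\int_0^1\{\theta_t-P_tg,\ u_t^+-u_t^--r_tg\}\,dt=\alpha-\int_0^1r_tQ_t\,dt+\int_0^1P_t\{u_t^+-u_t^-,g\}\,dt .
$$
For $s<t$ the even function $\theta_t-\theta_s$ takes values in $[0,1]$ on $K$. Hence $|Q_t-Q_s|\le\beta$.

In the symmetric case $P_t=0$ and $|Q_t|\le\beta$. So (\ref{e:r}) gives $m^2\tilde\alpha\ge\alpha-2\beta$.

In the general case $r_t=\dot P_t$ and $\{u_t^+,g\}=\dot Q_t$. Let $Q_*$ be the midpoint of the range of $Q_t$, so that $|Q_t-Q_*|\le\beta/2$. Integrating by parts, and using $\int_0^1r_t\,dt=0$ and (\ref{e:r}), we find
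$$
m^2\tilde\alpha=\alpha-2\int_0^1r_t(Q_t-Q_*)\,dt\ge\alpha-2\beta .
$$

In both cases $\tilde\alpha\ge(\alpha-2\beta)/4>\alpha/6$. Proposition~\ref{prop:embed} now gives $\bar c(K)\le6/\alpha$. This proves Theorems~\ref{th:cylsym} and \ref{th:cyl}. \qed

\end{document}
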